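\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Kb}{\overline{K}}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\hh}{\hat h}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Pn}{\mathbb P^n}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Pic}{Pic}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{D}[thm]{Definition}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}

\title[The generalized Lehmer problem over ramified extensions]{The generalized Lehmer problem for an arbitrary abelian variety over ramified extensions}
\author{Claude}
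\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field, with good reduction at a place $v$ above $p$. The generalized Lehmer Conjecture of David and Hindry predicts the optimal lower bound for the height of a point of $A$. They proved it, up to a logarithmic factor, when $A$ has complex multiplication.

We prove the conjecture up to a logarithmic factor, for every $A$, over any Galois extension which has finite residue degree at $v$ and over which $A$ has finite $p$-primary torsion. The ramification is not restricted.

We also prove it, up to $\varepsilon$ in the exponent, for points with enough tame ramification at $v$. Here the residue degrees are not restricted. The case of points which are almost unramified and have large residue degrees remains open.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. We suppose throughout that all endomorphisms of $A$ are defined over $K$. Fix a symmetric ample line bundle $L$, with N\'eron--Tate height $\hh$. For $P\in A(\Kb)$ we use the following terms.
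\begin{itemize}
\item $P$ is \emph{free} if it has infinite order modulo every abelian subvariety $B\ne A$.
\item The \emph{degree} of $P$ is $D=[K(P):K]$.
\item The \emph{obstruction index} $\omega=\omega(P)$ is the least $N\ge1$ such that a non-zero section of $L^N$, defined over $K$, vanishes at $P$.
\end{itemize}
A count of sections gives $\omega\ll D^{1/g}$. David and Hindry \cite{DH} proposed the following statement. Their index agrees with ours up to a bounded factor.

\begin{con}\label{con}
There exists $c>0$ such that, for every free point $P$:
\begin{enumerate}
\item $\hh(P)\ge c\,\omega^{-1}$.
\item If $A=A_1\times\dots\times A_r$ and $P=(P_1,\dots,P_r)$, then $\prod_i\hh(P_i)^{\dim A_i}\ge c\,D^{-1}$.
\end{enumerate}
\end{con}

For $A$ with C.M., bounds which are optimal up to logarithms are due to Laurent \cite{La} in dimension one and to David and Hindry \cite{DH} in general. The toric analogue is due to Dobrowolski \cite{Do} and to Amoroso and David \cite{AD}. These proofs lift a Frobenius map to an endomorphism. Recently Mello \cite{Me} obtained $D^{-1-o(1)}$ for an elliptic curve with a supersingular prime, where $[p]$ is such a lift. On a general abelian variety no lift is available. The best published bound for all points is Masser's $D^{-2g-1}(\log 3D)^{-2g}$, see \cite{Ma}, whereas $D^{-1/g}$ is expected for free points.

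This gap shaped the theory of unlikely intersections. Viada \cite{V08} considered a quasi-optimal Lehmer bound for general $A$ to be out of reach. She replaced it by a Bogomolov type bound, which Galateau \cite{Ga} then proved under a hypothesis on ordinary primes. The Zilber--Pink Conjecture for curves in abelian varieties is now a theorem \cite{HP}, and a proof in all dimensions has been announced \cite{OA}. Conjecture \ref{con} was bypassed and is still open.

In this article we obtain the conjectural exponent without any lift of Frobenius. We do not prove the whole conjecture: $A$ is arbitrary, but we need a condition on the field of $P$ at one place. Fix a finite place $v$ of $K$ where $A$ has good reduction, and let $p$ be its residue characteristic.

\begin{thm}\label{res}
Let $F/K$ be a Galois extension, possibly infinite, with finite residue degree at $v$. Suppose that $A(F)[p^\infty]$ is finite. Then there exist $c,\kappa>0$ such that, for every free $P\in A(F)$:
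\begin{enumerate}
\item $\hh(P)\ge c\,\omega^{-1}(\log3\omega)^{-\kappa}$.
\item If $A=A_1\times\dots\times A_r$, then $\prod_i\hh(P_i)^{\dim A_i}\ge c\,D^{-1}(\log 3D)^{-\kappa}$.
\end{enumerate}
\end{thm}

For instance, $F$ can be the field of all algebraic numbers whose conjugates over $K$ lie in $K_v(\mu_{p^\infty})$. The hypothesis on the torsion is automatic if the simple factors of $A$ have endomorphism ring $\Z$ and positive $p$-rank at $v$ (see \S\ref{tors}).

When the ramification is bounded as well, constant lower bounds are known, see \cite{BP} and \cite{Ka}. They are also known over abelian extensions \cite{BS}, and under bounded ramification at a place of bad reduction \cite{PS}. The result closest to Theorem \ref{res} is in \cite{Me}. It gives the bound $c/D$ on an elliptic curve when the residue degrees at a supersingular prime are bounded.

For the intersections of codimension one, which are infinite in the setting of \cite{V08}, we deduce:

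\begin{cor}\label{curve}
Let $E/K$ be an elliptic curve without C.M., ordinary at $v$. Let $F/K$ be Galois with finite residue degree at $v$. Let $C\subset E^r$, $r\ge2$, be an irreducible curve contained in no translate of a proper algebraic subgroup. Suppose that the coordinates of $x\in C(F)$ generate a group of rank $r-1$, and that $\sum a_ix_i=0$ with $a\in\Z^r$ primitive. Then
$$[K(x):K]\ge c\,|a|^2(\log 3|a|)^{-\kappa},$$
with $c,\kappa>0$ independent of $x$ and $a$.
\end{cor}

By B\'ezout's Theorem, this degree is $O(|a|^2)$.

As a second result, we allow arbitrary residue degrees. We say that a finite extension $K'/K$ is \emph{$(\theta,e)$-ramified} if the places $u\mid v$ at which it is tamely ramified of index at least $e$ satisfy $\sum_u[K'_u:K_v]\ge\theta[K':K]$.

\begin{thm}\label{ram}
For all $\varepsilon,\theta\in(0,1]$ there exist $e,c>0$ such that
$$\hh(P)\ge c\,\omega^{-1-\varepsilon}$$
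in each of the following cases.
\begin{enumerate}
\item For every abelian subvariety $B\ne A$, the field of definition of the image of $P$ in $A/B$ is $(\theta,e)$-ramified.
\item $A$ is simple, the conjugates of $P$ are distinct modulo torsion, and at least $\theta D$ of them lie in residue classes at $v$ containing $e$ or more conjugates.
\end{enumerate}
\end{thm}

The threshold $e$ does not depend on $P$. For $A$ simple, case (i) is a condition on $K(P)$ alone and gives $\hh(P)\gg D^{-(1+\varepsilon)/g}$. For $g\ge2$ this implies the classical Lehmer inequality $\hh(P)\gg D^{-1}$ for these points.

The proofs have two steps.
\begin{itemize}
\item[(1)] If $P$ is too small then, modulo an abelian subvariety, its conjugates can be separated by sections of degree not much larger than $\omega$ (Proposition A).
\item[(2)] A set which is separated in low degree, and which is crowded modulo $v$, contains a point which is not small (Proposition B).
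\end{itemize}
Both steps use the inseparability of multiplication by a prime in its own characteristic. After multiplying by a power of that prime, the values of sections span a module with few generators, up to a very small error. This makes an interpolation determinant highly divisible.

Several ingredients come from earlier work. Step (1) is a Bogomolov type statement. We prove it directly, since \cite{Ga} needs ordinary primes. Its treatment of Hilbert functions and of torsion translates follows Amoroso and Viada \cite{AV09,AV12}, and its congruence is that of \cite{AD}. The complements of \S\ref{compl} are a variant of the Gauss-reduced morphisms of \cite{V08}. The use of ramification in place of Frobenius goes back to the work on abelian extensions, see \cite{AZ}. In dimension one, clusters of ramified conjugates are used in \cite{Me}.

\section{Preliminaries}

\subsection{Conventions}
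The constants $c_i$ and $\kappa$, and those implied by $\ll$, depend only on $A,K,L,v$. In the proof of Theorem \ref{res} they may also depend on $F$. The value of $\kappa$ may increase from line to line. For a finite group $\Sigma$, we denote by $|\Sigma|_p$ the $p$-part of its order.

\subsection{The embedding}
Changing $L$ changes $\hh$ and $\omega$ by bounded factors, so we may choose it. Call a finite place \emph{good} if $A$ has good reduction there. Let $R\subset K$ be the ring of elements integral at all good places, and let $\mathcal A/R$ be the abelian scheme extending $A$. Take a symmetric ample rigidified bundle $L_0$ on $\mathcal A$. Let $L$ be an even power of $L_0$ which is very ample and whose ring of sections is generated in degree one.

A set of generators of $H^0(\mathcal A,L)$ embeds $\mathcal A$ in $\Pn_R$. Over every $R$-algebra, all sections of $L^N$ are restrictions of forms of degree $N$. Fix an integer $c_0\ge3$ such that $A$ is cut out by forms of degree $c_0$.

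For $\alpha\in\Pic^0(A)$, the bundle $L\otimes\alpha^{-1}$ is a translate of $L$, so it has no base point. Hence \emph{the zero set of a section of $L^N\otimes\alpha$ is cut out in $A$ by forms of degree $N+1$}. This applies to translates of sections of $L^N$.

\begin{lem}\label{mult}
If $e>gm^2$ and $N\ge1$, then the map
$$H^0(A,L^e)\otimes[m]^*H^0(A,L^N)\to H^0(A,L^{m^2N+e})$$
is surjective.
\end{lem}
\begin{proof}
Put $\mathcal E=[m]_*L^e$. For $1\le i\le g$ we have $H^i(\mathcal E\otimes L^{-i})=H^i(L^{e-im^2})=0$. So $\mathcal E$ is $0$-regular. By \cite[Lecture 14]{Mu}, $H^0(\mathcal E)\otimes H^0(L^N)\to H^0(\mathcal E\otimes L^N)$ is surjective. The projection formula concludes the proof.
\end{proof}

\subsection{Hilbert functions}
For a reduced closed set $V\subset\Pn$, let $H(V,N)$ be the codimension, among the forms of degree $N$, of those vanishing on $V$. We use the bounds of Chardin \cite{Ch} and of Chardin and Philippon \cite[Corollaire 3]{CP}; see also \cite{AV09}.

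\begin{thm}\label{hilb}
Let $V\subset\Pn$ have pure dimension $d$.
\begin{enumerate}
\item $H(V,N)\le\binom{N+d}{d}\deg V$.
\item Suppose that $V$ is a union of irreducible components of an intersection of hypersurfaces of degree at most $\delta$. Put $\nu=(n-d)(\delta-1)$. Then, for $N>\nu$,
$$H(V,N)\ge\binom{N-\nu+d}{d}\deg V.$$
\end{enumerate}
\end{thm}

\subsection{Finite sets}
Let $X\subset A(\Kb)$ be finite and non-empty. We define:
\begin{itemize}
\item $h(X)=\max_{x\in X}\hh(x)$.
\item $\omega(X)$ is the least $N\ge1$ such that a non-zero section of $L^N$ vanishes on $X$.
\item $\sep(X)$ is the least $N\ge1$ such that, for every $y\in A(\Kb)$, some section of $L^N$ vanishes on $X\setminus\{y\}$ and not at $y$.
\end{itemize}
If $X$ is the Galois orbit of $P$, then $\omega(X)=\omega(P)$. For $N\ge\sep(X)$ we have $H(X,N)=|X|$. In particular $|X|\ll\sep(X)^g$.

\begin{lem}\label{sep}
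The following hold.
\begin{enumerate}
\item $\sep(X\cup X')\le\sep(X)+\sep(X')$.
\item $\sep([m]X)\le m^{2g}(\sep(X)+1)$.
\item If $H(X,N)=|X|$, then $\sep(X)\le N+1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Multiply the sections.

(ii) We may suppose $m\ge2$. Let $N$ be the right hand side. A translation increases $\sep$ by at most $1$, so $\sep(X+A[m])\le N$. Let $y=[m]y_1$. Since $N+m^{2g}\le m^2N$, some section of $[m]^*L^N$ is non-zero at $y_1$ and vanishes at all other points of $(X\cup\{y_1\})+A[m]$. The sum of its translates by $A[m]$ descends to the required section of $L^N$.

(iii) For $x\in X$, let $f_x$ have degree $N$ and vanish on $X\setminus\{x\}$ but not at $x$. It remains to treat $y\notin X$. If some $f_x(y)\ne0$, multiply $f_x$ by a linear form vanishing at $x$ and not at $y$. Otherwise, take any form of degree $N$ which is non-zero at $y$, and subtract a suitable combination of the $f_x$.
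\end{proof}

Let $\Sigma\subset A(\Kb)$ be a finite Galois-stable subgroup. A \emph{$\Sigma$-orbit} is a set of the form $\Gal(\Kb/K)x+\Sigma$. All its points have the same height.

\section{Reduced complements}\label{compl}

A \emph{complement} of an abelian subvariety $B$ is an abelian subvariety $A'$ with $A'+B=A$ and $A'\cap B$ finite. We need complements which stay away from $B$ both at infinity and at $p$.

\begin{lem}\label{gauss}
There is a finite set of abelian subvarieties of $A$ in which every abelian subvariety $B$ has a complement $A'$ such that $|A'\cap B|_p\ll1$ and
$$\hh(x')\ll\hh(x'+b)\qquad\text{for all }x'\in A'(\Kb),\ b\in B(\Kb).$$
\end{lem}
\begin{proof}
Abelian subvarieties $B$ correspond to right ideals $I_B$ of the semisimple algebra $\mathfrak E=\End(A)\otimes\Q$. Complements correspond to decompositions $\mathfrak E=I_{A'}\oplus I_B$. The component $\phi$ of $1$ in $I_{A'}$ is the projector onto $A'$ along $B$.

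It suffices to bound $\phi$ in $\mathfrak E\otimes\R$ and in $\mathfrak E\otimes\Q_p$. Indeed, the first bound gives the inequality on heights. The second gives an integer $a\ge1$ with bounded $p$-part such that $a\phi\in\End(A)$. This endomorphism is $[a]$ on $A'$ and zero on $B$, so $a$ kills $A'\cap B$.

Enumerate the abelian subvarieties and fix norms on the two algebras. Suppose that, for every $k$, some $B_k$ has no complement among the first $k$ subvarieties with both norms of $\phi$ at most $k$. Pass to a subsequence in which all $I_{B_k}$ are isomorphic to one right ideal $I$, and converge in the real and $p$-adic Grassmannians. The limits $I_\infty$ and $I_p$ are right ideals with the same character as $I$. So they are obtained from $I\otimes\R$ and $I\otimes\Q_p$ by left multiplication by units.

Let $J$ be a right ideal complementary to $I$. The conditions that $u$ be invertible and that $uJ$ be complementary to $I_\infty$, respectively to $I_p$, are Zariski open and non-empty. Hence some $u\in\mathfrak E$ satisfies both. For large $k$, the ideal $uJ$ is complementary to $I_{B_k}$, and the projectors converge for both norms. This is a contradiction.
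\end{proof}

\section{A determinant inequality}

Let $w$ be a good place, with ring of integers $\mathcal O_w\subset K_w$, uniformizer $\pi$ and residue field of cardinality $\mathrm Nw$. Fix an embedding of $\Kb$ in an algebraic closure of $K_w$, and let $\Ob$ be the ring of integers of that closure. Projective coordinates are \emph{normalized} if they lie in $\Ob$ and one of them is a unit.

\begin{D}
Let $U\subset A(\Kb)$ be finite, with normalized coordinates, and let $N,G\ge1$ be integers. Consider the vectors $(f(z))_{z\in U}$, for all forms $f$ of degree $N$ over $\mathcal O_w$. We denote by $r_w(U,N,G)$ the least $r$ such that, modulo $\pi^G$, they lie in a submodule of $\Ob^U$ with $r$ generators.
\end{D}

This number does not depend on the choice of normalized coordinates. It is at most $|U|$ and it is subadditive in $U$.

\begin{lem}\label{det}
There exists $c_1\ge1$, independent of $w$, with the following property. Let $U$ be finite and Galois-stable, let $N\ge2$ and $0<\eta\le1$. If
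$$r_w(U,N,G)\le(1-\eta)H(U,N)\qquad\text{and}\qquad \eta G\ge c_1\log N,$$
then $h(U)\ge1/N$.
\end{lem}
\begin{proof}
Represent $[2]$ by a tuple $\Phi_2$ of quartic forms over $R$ without common zero on $\mathcal A$. For a place $u$ and a non-zero vector $x$ on the cone over $A$, put
$$\lambda_u(x)=\lim_{i\to\infty}4^{-i}\log\|\Phi_2^i(x)\|_u.$$
Then $\lambda_u\circ\Phi_2=4\lambda_u$ and $|\lambda_u(x)-\log\|x\|_u|\le C_u$. The constant $C_u$ depends only on the place of $K$ below $u$, and is zero at good places. The sum of the $\lambda_u$, with the usual weights, is $\hh$.

We claim that $H^0(A,L^N)$ is spanned by forms $f$ over $R$ such that
\begin{equation}\label{small}
\log|f(x)|_u\le N\lambda_u(x)+(4g+4)(1+\log_4N)\,C_u\qquad\text{for all }u.
\end{equation}
For $N\le4g+4$, take the monomials. Otherwise write $N=4N'+e$ with $4g<e\le4g+4$. By Lemma \ref{mult}, we can take the products of a monomial of degree $e$ with $f'\circ\Phi_2$, where $f'$ runs over the forms already chosen in degree $N'$.

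Put $H=H(U,N)\ll N^g$. Choose $H$ such forms $f_i$ and $H$ points $z_k\in U$ with $\Delta=\det(f_i(z_k))\ne0$. We work over a Galois extension of $K$ containing coordinates of these points. By (\ref{small}),
$$\log|\Delta|_u\le N\sum_k\lambda_u(z_k)+C'_uH\log N,$$
where $C'_u$ is again bounded and zero at good places.

The set $U$ is Galois-stable, so the bound on $r_w$ holds at every $u\mid w$. In normalized coordinates, our matrix is thus congruent modulo $\pi^G$ to an integral matrix of rank at most $(1-\eta)H$. At these places we can therefore subtract $\eta HG\log|\pi|_u^{-1}$ from the bound. The product formula gives
$$\eta G\,\frac{\log \mathrm Nw}{[K:\Q]}\le Nh(U)+O(\log N).$$
Since $\mathrm Nw\ge2$, the lemma follows.
\end{proof}

\section{Multiplication by the residue characteristic}

We keep the place $w$, and we denote its residue characteristic by $\ell$. For a vector $x$, we write $x^q$ for the vector of the $q$-th powers of its entries. We denote by $\partial_\lambda$, $\lambda\in\mathbb N^{n+1}$, the divided derivatives, so that
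\begin{equation}\label{taylor}
f(z+\pi^a\xi)=\sum_\lambda\pi^{a|\lambda|}\,\xi^\lambda\,\partial_\lambda f(z).
\end{equation}

\begin{lem}\label{lift}
The map $[\ell]$ is represented by a tuple $\Phi$ of forms of degree $\ell^2$ over $\mathcal O_w$, which preserves normalized coordinates on $A$ and satisfies:
\begin{enumerate}
\item For $q=\ell^i$, we have $\Phi^i(x)\equiv\Theta(x^q)\bmod\pi$, with $\Theta$ a tuple of forms of degree $q$ over $\mathcal O_w$.
\item If $y,y'\in\Ob^{n+1}$ and $y\equiv y'\bmod\pi$, then $\Phi^b(y)\equiv\Phi^b(y')\bmod\pi^{b+1}$ for all $b\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
On the special fibre, $[\ell]=\mathrm{Ver}\circ\mathrm{Fr}$, where $\mathrm{Fr}(x)=x^\ell$. The bundle $\mathrm{Ver}^*L_0\otimes(L_0^{(\ell)})^{-\ell}$ becomes trivial under $\mathrm{Fr}^*$, so it lies in $\Pic^0$. It is symmetric, so its square is trivial. As $L$ is an even power of $L_0$, the map $\mathrm{Ver}$ is given by a tuple $\Psi$ of forms of degree $\ell$.

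Represent $[\ell]$ on $\mathcal A$ by forms $\Phi$ of degree $\ell^2$ without common zero. After scaling by a unit, $\Phi$ agrees with $\Psi(x^\ell)$ on the special fibre. By flatness, the equations of that fibre lift to equations of $\mathcal A$. So we can arrange that $\Phi(x)=\Psi(x^\ell)+\pi\Phi_1(x)$ as polynomials over $\mathcal O_w$.

Part (i) follows by induction on $i$. Part (ii) follows by induction on $b$, because $y\equiv y'\bmod\pi^a$ with $a\ge1$ implies $y^\ell\equiv y'^\ell\bmod\pi^{a+1}$.
\end{proof}

We now bound $r_w$ in two situations. In the first, the points lie on a variety of known degree.

\begin{lem}\label{locA}
Let $V\subset A$ be defined over $K$, of pure dimension $d$. Let $Y\subset V(\Kb)$ be finite and let $q=\ell^i$ be a power of $\mathrm Nw$. Then
$$r_w([q]Y,N,G)\le G^{2n+1}(2qN)^d\deg V.$$
\end{lem}
\begin{proof}
Let $\varphi$ be a form over $\mathcal O_w$ which vanishes to order at least $G$ along $V$, and let $y\in Y$ be normalized. Following \cite{AD}, we show that
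\begin{equation}\label{frob}
\varphi(y^q)\equiv0\bmod\pi^G.
\end{equation}
The ring of integers of the field generated over $K_w$ by the coordinates of $y$ has the form $\mathcal O_w[\vartheta]$. Write $y=a(\vartheta)$ with $a\in\mathcal O_w[T]^{n+1}$, and let $\mu$ be the minimal polynomial of $\vartheta$. For $|\lambda|<G$, the polynomial $\partial_\lambda\varphi(a(T))$ is divisible by $\mu^{G-|\lambda|}$. Modulo $\pi$ we have $\mu(\vartheta^q)\equiv0$ and $y^q\equiv a(\vartheta^q)$. Expanding $\varphi$ at $a(\vartheta^q)$ gives (\ref{frob}).

Among the forms of degree $\nu\le qN$ over $\mathcal O_w$, those vanishing to order $G$ along $V$ form a direct summand. Its corank is at most $G^n(2qN)^d\deg V$. Indeed, on each component it suffices to impose the vanishing of the derivatives of order less than $G$ in $n-d$ generically transversal directions, and Theorem \ref{hilb} (i) applies to each derivative. By (\ref{frob}), the vectors $(\varphi(y^q))_{y\in Y}$, for all forms $\varphi$ of degree $\nu$, need at most $G^n(2qN)^d\deg V$ generators modulo $\pi^G$.

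The point $[q]y$ has normalized coordinates $\Theta(y^q)+\pi\xi_y$. By (\ref{taylor}), the value there of a form $f$ of degree $N$ is, modulo $\pi^G$,
$$\sum_{|\lambda|<G}\pi^{|\lambda|}\,\xi_y^\lambda\,(\partial_\lambda f\circ\Theta)(y^q).$$
There are at most $G^{n+1}$ indices $\lambda$. For each of them, $\partial_\lambda f\circ\Theta$ is a form of degree $q(N-|\lambda|)$, or zero.
\end{proof}

In the second situation, the points have few distinct reductions. Let $K^{\rm ur}$ be the maximal unramified extension of $K_w$, with ring of integers $\mathcal O^{\rm ur}$. Put $e(y)=[K^{\rm ur}(y):K^{\rm ur}]$. This is the size of the orbit of $y$ under the inertia group. We denote the reduction map by $\red$. The next bound does not depend on $N$.

\begin{lem}\label{locB}
Let $Y\subset A(\Kb)$ be finite and stable under inertia. Let $q=\ell^i$ and $m=\ell^bq$. Let $M\ge1$ and $G=(b+1)M$. Then
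$$r_w([m]Y,N,G)\le M^{n+1}|\red Y|+2G^{n+2}\,\frac{|Y|}{q}.$$
\end{lem}
\begin{proof}
In each residue class, we scale a fixed unit coordinate to $1$. Then conjugate points have conjugate coordinates, and $[m]y$ has normalized coordinates $\Phi^{b+i}(y)$. We count generators for vectors indexed by $Y$. Choosing one preimage of each point of $[m]Y$ then gives the lemma.

\emph{Small orbits.} Consider the points $y$ with $e(y)\le q$ in a given residue class. Let $y_0$ be a vector over $\mathcal O^{\rm ur}$ with the same reduction. The entries of $y-y_0$ have absolute value at most $|\pi|^{1/q}$. So $y^q\equiv y_0^q\bmod\pi$. By Lemma \ref{lift},
$$\Phi^{b+i}(y)=z_0+\pi^{b+1}\xi_y,\qquad z_0=\Phi^b(\Theta(y_0^q)).$$
By (\ref{taylor}), the vectors $(\xi_y^\lambda)_y$ with $|\lambda|<M$ are generators modulo $\pi^G$. This gives at most $M^{n+1}$ generators for each class.

\emph{Large orbits.} Consider an inertia orbit $\{\tau y\}$ of size $e>q$. Let $\varpi$ be a uniformizer of $K^{\rm ur}(y)$, and write $y=a(\varpi)$ with $a\in\mathcal O^{\rm ur}[T]^{n+1}$. Modulo $\pi$, the vector $a(T)^q$ is a polynomial in $T^q$. By Lemma \ref{lift} (i), there is $\beta\in\mathcal O^{\rm ur}[T]^{n+1}$ such that
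$$\Phi^{b+i}(\tau y)=\beta\big((\tau\varpi)^q\big)+\pi\xi_\tau\qquad\text{for all }\tau.$$
Now $(\tau\varpi)^{qk}\equiv0\bmod\pi^G$ for $k\ge Ge/q$. By (\ref{taylor}), the vectors $(\xi_\tau^\lambda(\tau\varpi)^{qk})_\tau$ with $|\lambda|<G$ and $0\le k<Ge/q$ are generators. Their number is at most $G^{n+1}(Ge/q+1)\le2G^{n+2}e/q$. We sum over the orbits.
\end{proof}

\section{The Proof of Theorems \ref{res} and \ref{ram}}

We first state the two key propositions and deduce the theorems. The propositions are proven in \S\ref{partI} and \S\ref{partII}. From now on, inertia and reduction refer to $v$.

\begin{propA}
There is a finite set $\mathcal C$ of abelian subvarieties of $A$ with the following property. Let $X$ be a $\Sigma$-orbit and put $\omega=\omega(X)$. Then either
\begin{equation}\label{goal}
h(X)\gg\omega^{-1}(\log3\omega)^{-\kappa},
\end{equation}
or there exist an abelian subvariety $B\ne A$ and a complement $A'\in\mathcal C$ of $B$ such that
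$$X'=(X+B)\cap A'\qquad\text{and}\qquad\Sigma'=(\Sigma+B)\cap A'$$
satisfy
$$h(X')\ll h(X),\qquad|\Sigma'|_p\ll|\Sigma|_p,\qquad\sep(X')\ll\omega(\log3\omega)^\kappa.$$
\end{propA}

The set $X'$ is a $\Sigma'$-orbit. Each $A'\in\mathcal C$ has good reduction at $v$, and we compute $\sep(X')$ in a fixed embedding of $A'$ as in \S2.

\begin{D}[Crowded sets]
Let $0<\theta\le1$ and $E,t\ge1$. A finite Galois-stable set $X$ is $(\theta,E,t)$-crowded if, for every power $m$ of $p$, there is a subset $Y\subset X$ stable under inertia such that
$$|[m]Y|\ge\theta\,|[m]X|,\qquad|Y|\le t\,|[m]Y|,\qquad|\red Y|\le|[m]Y|/E.$$
\end{D}

\begin{propB}
There exists $\kappa_0\ge1$ with the following property. Let $X$ be $(\theta,E,t)$-crowded and put $s=\sep(X)$. Suppose that $\varepsilon_0=\kappa_0\,\theta^{-1}E^{-1/\kappa_0}$ is at most $1$. Then
$$h(X)\gg\big(t\,\theta^{-1}\log3s\big)^{-\kappa_0}\,s^{-1-\varepsilon_0}.$$
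\end{propB}

\begin{proof}[Proof of Theorem \ref{res}]
Let $X$ be a $\Sigma$-orbit of free points, with $|\Sigma|$ prime to $p$. Suppose that
\begin{equation}\label{rat}
\tau x-x\in\Sigma\qquad\text{for all }x\in X,\ \tau\in\Gal(\Kb/F).
\end{equation}
We show that (\ref{goal}) holds. The case $\Sigma=0$ is part (i).

We may assume the second alternative of Proposition A. Put $s=\sep(X')$. The points of $X'$ have infinite order, and $|\Sigma'|_p\ll1$. Let $J$ be a positive integer. Since $|\Sigma'|\le|X'|\ll s^g$, there are $J$ primes $k_j\ll(J+\log3s)^2$ which do not divide $|\Sigma'|$. Define
$$W=\bigcup_{j=1}^J[k_j]X'.$$
These $J$ sets have distinct heights, and each contains a coset of $\Sigma'$. So $|W|\ge J|\Sigma'|$. Moreover (\ref{rat}) holds with $W,\Sigma'$ in place of $X,\Sigma$. This has two consequences.

First, let $k_F$ be the finite residue field of $F$, with Frobenius $\phi$. For $y\in W$ we have $(\phi-1)\red(y)\in\red\Sigma'$. The kernel of $\phi-1$ is the group of $k_F$-points of the reduction of $A'$. Hence $|\red W|\ll|\Sigma'|$.

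Secondly, suppose that two points of $W$ differ by a point $T$ of $p$-power order. For $\tau\in\Gal(\Kb/F)$, the point $\tau T-T$ lies in the $p$-part of $\Sigma'$. So $|\Sigma'|_pT\in A(F)[p^\infty]$, and there are boundedly many such $T$. Thus, for $m$ a power of $p$, the fibres of $[m]$ on $W$ have at most $t\ll1$ elements.

Taking $Y=W$, we see that $W$ is $(1,E,t)$-crowded with $E\gg J$, for $J$ large. By Lemma \ref{sep},
$$\sep(W)\ll(J+\log3s)^{4g+1}s,\qquad h(W)\ll(J+\log3s)^4\,h(X).$$
Choose $J$ to be a large constant multiple of $(\log3s)^{\kappa_0}$. Then $\varepsilon_0\le1$ and $\sep(W)^{\varepsilon_0}\ll1$. Proposition B, applied in $A'$, gives $h(X)\gg s^{-1}(\log3s)^{-\kappa}$. This proves (\ref{goal}).

For part (ii), put $h_i=\hh(P_i)$, $h=\min h_i$ and $g_i=\dim A_i$. By \cite{Ma}, $h\gg D^{-\kappa}$. So we may assume that $\log(h_i/h)\ll\log3D$ for all $i$, as otherwise the product exceeds $1$. Choose integers $a_i$ prime to $p$ with $h_i/h\le a_i^2\ll h_i/h$.

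Let $\Sigma$ be the kernel of the isogeny $[a_1]\times\dots\times[a_r]$, and let $X$ be the preimage of the Galois orbit of $P$. Then $X$ is a $\Sigma$-orbit of free points which satisfies (\ref{rat}). We have $h(X)\ll h$ and
$$\omega(X)^g\ll|X|=D\prod_ia_i^{2g_i}\ll D\,h^{-g}\prod_ih_i^{g_i}.$$
In particular $\log3\omega(X)\ll\log3D$. The $g$-th power of (\ref{goal}) gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curve}]
By \cite[Theorem 1]{V03}, the height of $x$ is bounded in terms of $C$. So the quadratic form $u\mapsto\hh(\sum u_ix_i)$ on $\Z^r/\Z a$ is bounded by a constant times the quotient Euclidean form. For the latter, the lattice has covolume $|a|^{-1}$. By Minkowski's second theorem, $\sum\Z x_i$ contains $r-1$ independent points whose heights have product $O(|a|^{-2})$. They form a free point of $E^{r-1}(F)$, defined over $K(x)$. Apply Theorem \ref{res} (ii) and \S\ref{tors}.
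\end{proof}

\begin{proof}[Proof of Theorem \ref{ram}]
Apply Proposition A to the Galois orbit $X$ of $P$, with $\Sigma=0$. We may assume the second alternative. We show that $X'$ is $(\theta,e/t,t)$-crowded for some $t\ll1$. For $e$ large we then have $\varepsilon_0\le\varepsilon/2$, and Proposition B concludes the proof.

In case (ii) we have $B=0$ and $X'=X$. We take $t=1$, and for $Y$ the set of conjugates in the residue classes containing at least $e$ of them.

In case (i), let $\psi:A'\to A/B$ be the natural isogeny. Its kernel is $\Sigma'$, and $X'$ is the preimage of the Galois orbit of the image of $P$. Let $X_1$ be the set of $y\in X'$ such that $e(\psi y)$ is prime to $p$ and at least $e$. By hypothesis $|X_1|\ge\theta|X'|$. Let $m$ be a power of $p$. The fibres of $[m]$ on a $\Sigma'$-orbit have equal size, so $|[m]X_1|\ge\theta|[m]X'|$.

Let $y\in X_1$. An inertia element fixing $\psi y$ moves $y$ by a point of $\Sigma'$ which reduces to zero, hence by a point of $p$-power order. So $e(y)/e(\psi y)\le|\Sigma'|_p$, and the $p$-part of $e(y)$ is bounded.

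The inertia elements fixing $my$ act on $[m]^{-1}(my)$ by affine maps. So $e(y)/e(my)$ divides the order of the affine group of $A'[m]$. The prime-to-$p$ part of that order divides $|\mathrm{GL}_{2g}(\mathbb F_p)|$. Hence $e(y)/e(my)\le t$ with $t\ll1$.

Let $Y$ consist of one inertia orbit of $X_1$ above each inertia orbit of $[m]X_1$. Then $[m]Y=[m]X_1$ and $|Y|\le t|[m]Y|$. Each orbit of $Y$ has a single reduction, and its image has at least $e/t$ points. So $|\red Y|\le t|[m]Y|/e$.
\end{proof}

\section{PART I: The Reduction to a separated Set}\label{partI}

Let $X$ be a $\Sigma$-orbit. Let $\Gamma$ be the group of permutations of $A(\Kb)$ generated by $\Gal(\Kb/K)$ and the translations by $\Sigma$. It is transitive on $X$.

For $N\ge c_0$, let $Z(N)$ be the common zero set of all sections of all bundles $L^N\otimes\alpha$, $\alpha\in\Pic^0(A)$, which vanish on $X$. This set is $\Gamma$-stable and decreases with $N$. All its translates are cut out in $\Pn$ by forms of degree at most $N+1$.

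In the next two lemmas, $V_1$ is an irreducible component of $Z(\delta)$ over $\Kb$, of dimension $d$, and $V=\Gamma V_1$. By B\'ezout's Theorem, $\deg V\le(\delta+1)^n$. We call an integer $m$ \emph{admissible} if $V_1+T\not\subset V$ for every non-zero $T\in A[m]$. This notion does not depend on the choice of the component $V_1$ of $V$.

\begin{lem}\label{primes}
Suppose that $\Stab V_1$ is finite. The number of primes having a non-admissible power is $\ll\log\delta$.
\end{lem}
\begin{proof}
Let $\ell_1,\dots,\ell_k$ be such primes. Start from $V_1$. At step $j$, either stay, or move to a component of $V$ by a non-zero translation of $\ell_j$-power order. We obtain $2^k$ points $T$ with $V_1+T\subset V$. They are distinct, since their orders have distinct sets of prime divisors. So $2^k\le\deg V\cdot|\Stab V_1|$.

Finally, $\Stab V_1=\bigcap_{y\in V_1}(V_1-y)$ is cut out by forms of degree at most $\deg V_1+c_0$. So it has at most $(\deg V_1+c_0)^n$ points.
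\end{proof}

\begin{lem}\label{image}
If $m$ is admissible and $N\ge2n\,m^{6g^2}(\delta+1)$, then
$$H([m]V,N)\gg(m^2N)^d\deg V.$$
\end{lem}
\begin{proof}
For $S\subset A[m]$, put $Z_S=\bigcap_{T\in S}(Z(\delta)+T)$. Let $S_0$ be the set of $T\in A[m]$ with $V_1\subset Z(\delta)+T$. It contains $0$, so $V_1$ is a component of $Z_{S_0}$.

Let $Z^*$ be the union of the $Z_S$, where $S$ runs over the sets $\tau S_0+T$ with $\tau\in\Gal(\Kb/K)$ and $T\in A[m]$. There are at most $m^{6g^2}$ such sets. So $Z^*$ is cut out by forms of degree at most $m^{6g^2}(\delta+1)$.

If $V_1\subset Z_S$ for one of these $S$, then $S\subset S_0$, and so $S=S_0$ by cardinality. Hence $V_1$ is a component of $Z^*$. Since $Z^*$ is stable under $\Gamma$ and $A[m]$, the set $\widetilde V=V+A[m]$ is a union of components of $Z^*$. As $m$ is admissible, $\deg\widetilde V=m^{2g}\deg V$.

Put $e=(g+1)m^2$. Theorem \ref{hilb} (ii) gives
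$$H(\widetilde V,m^2N+e)\gg m^{2g}(m^2N)^d\deg V.$$
By Lemma \ref{mult}, the left hand side is at most $h^0(L^e)\,H([m]V,N)$. Since $h^0(L^e)\ll m^{2g}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition A]
We argue by induction on $g$. For an integer $Q\ge2$, put
$$N_i=c_0\,\omega\,Q^i\quad(0\le i\le g),\qquad\Lambda=\log N_g.$$
In Case (3) we need $Q\ge c_2\Lambda^{\kappa_1}$, for constants $c_2,\kappa_1$ which do not depend on $Q$. We can choose such a $Q$ with $Q\ll(\log3\omega)^{\kappa_1}$. Then $N_g\ll\omega(\log3\omega)^\kappa$.

Fix $x\in X$. The dimensions at $x$ of $Z(N_0)\supset\dots\supset Z(N_g)$ lie between $0$ and $g-1$. So two consecutive ones are equal, say to $d$, for the indices $i$ and $i+1$. Let $V_1$ be a component of $Z(N_{i+1})$ through $x$, of dimension $d$. It is also a component of $Z(N_i)$. The set $V=\Gamma V_1$ contains $X$ and is defined over $K$.

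\smallskip
\emph{Case (1): $d=0$.} Then $V=X$. Theorem \ref{hilb} (ii) gives $H(X,nN_i+1)=|X|$. By Lemma \ref{sep}, $\sep(X)\ll N_g$. The second alternative holds with $B=0$ and $A'=A$.

\smallskip
\emph{Case (2): $\Stab V_1$ is infinite.} Let $B$ be its identity component. Then $0\ne B\ne A$. As $B$ is defined over $K$, we have $X+B\subset V$. Let $A'$ be the complement given by Lemma \ref{gauss}, and define $X',\Sigma'$ as in the statement. Then
$$h(X')\ll h(X),\qquad|\Sigma'|_p\le|\Sigma|_p\,|A'\cap B|_p\ll|\Sigma|_p.$$
Some non-zero section of $L^{N_i+1}$ vanishes on $V$. Since $A=A'+B$, one of its translates by $B$ is non-zero on $A'$. That translate vanishes on $X'$. So, in $A'$, we have $\omega(X')\ll N_g$.

We apply the induction hypothesis to $X'\subset A'$; there are finitely many possible $A'$. The first alternative for $X'$ implies (\ref{goal}). The second gives $B'\ne A'$ and a complement $A''$ of $B'$ in $A'$. Then $A''$ is a complement of $B+B'$ in $A$, and
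$$(X'+B')\cap A''=(X+B+B')\cap A''.$$
The same relation holds for $\Sigma$. So the second alternative holds for $X$.

\smallskip
\emph{Case (3): $d\ge1$ and $\Stab V_1$ is finite.} By Lemma \ref{primes}, there is a prime $\ell\ll\Lambda^2$ which lies below a good place $w$ and whose powers are all admissible. Put $G=\lceil2c_1\Lambda\rceil$. Let $q$ be the least power of $\mathrm Nw$ with $q\ge c_3G^{2n+1}$, where $c_3$ is a large constant. Put
$$N=2n\,q^{6g^2}(N_i+1).$$
We have $q\ll\Lambda^{2[K:\Q]+2n+1}$. So we can fix $c_2$ and $\kappa_1$ in such a way that $q^2N\le QN_i=N_{i+1}$.

A section of $L^N$ which vanishes on $[q]X$ pulls back to a section of $L^{q^2N}$ which vanishes on $X$. The pull-back vanishes on $Z(q^2N)$, which contains $V$. Therefore, by Lemma \ref{image},
$$H([q]X,N)=H([q]V,N)\gg(q^2N)^d\deg V.$$
Comparing with Lemma \ref{locA}, we get
$$\frac{r_w([q]X,N,G)}{H([q]X,N)}\ll\frac{G^{2n+1}}{q^d}\le\frac1{c_3}.$$
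For $c_3$ large, the ratio is at most $1/2$. Lemma \ref{det} gives $q^2h(X)\ge1/N$. Hence $h(X)\ge1/N_g$, which is (\ref{goal}).
\end{proof}

\section{PART II: The Height of a crowded Set}\label{partII}

Lemma \ref{det} requires a precision $\pi^G$ with $G$ of size $\log s$. Contraction by $[p^b]$ alone would need $p^b$ to be a fixed power of $s$. Crowding allows us to keep the Taylor terms of order less than $M$, which divides $b$ by $M$.

\begin{proof}[Proof of Proposition B]
Put $\Lambda=c_4\log(3st/\theta)$, with $c_4\ge3$ to be chosen. Define
$$G_0=\lceil2c_1\Lambda/\theta\rceil,\qquad M_0=\big\lfloor(E/4)^{1/(n+1)}\big\rfloor,\qquad M=\min(M_0,G_0).$$
We take $\kappa_0\ge n+1$. The hypothesis $\varepsilon_0\le1$ then implies $E\ge4$, and $M_0\ge E^{1/\kappa_0}/4$. Thus
\begin{equation}\label{Mzero}
\frac1{\theta M_0}\le\frac{4\varepsilon_0}{\kappa_0}.
\end{equation}
Put $b=\lceil G_0/M\rceil-1$ and $G=(b+1)M$. Then $G_0\le G\le2G_0$ and $b\le G_0/M_0$. Let $q$ be the least power of $p$ with $q\ge8tG^{n+2}$. Finally put
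$$m=p^bq,\qquad N=m^{2g}(s+1).$$
For a constant $c_5$ independent of $c_4$ and $\kappa_0$, we have
\begin{equation}\label{logm}
\log m\le c_5\Big(\log\frac{3t}{\theta}+\log\Lambda+\frac{\Lambda}{\theta M_0}\Big).
\end{equation}
Suppose that $\kappa_0\ge32gc_5$. By (\ref{Mzero}), the last term contributes at most $\Lambda/4$ to $\log N$. So we can fix $c_4$ large enough that $\log N\le\Lambda$.

By Lemma \ref{sep}, $H([m]X,N)=|[m]X|$. Let $Y$ be the subset which the definition of a crowded set attaches to $m$. Lemma \ref{locB}, with $w=v$, gives
$$r_v([m]Y,N,G)\le\Big(\frac{M^{n+1}}{E}+\frac{2tG^{n+2}}{q}\Big)|[m]Y|\le\frac12\,|[m]Y|.$$
Each remaining point of $[m]X$ needs one generator. Hence
$$r_v([m]X,N,G)\le\Big(1-\frac\theta2\Big)H([m]X,N).$$
Since $\theta G/2\ge c_1\log N$, Lemma \ref{det} gives $m^2h(X)\ge1/N$. Thus
$$h(X)\ge\frac1{2s\,m^{2g+2}}.$$
By (\ref{Mzero}) and (\ref{logm}),
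$$m\le(3t\Lambda/\theta)^{c_5}\,(3st/\theta)^{4c_4c_5\varepsilon_0/\kappa_0}.$$
For $\kappa_0$ large, this is the stated bound.
\end{proof}

\section{Final Remarks}

\subsection{The hypothesis on the torsion}\label{tors}
Let $F/K$ be Galois with finite residue degree at $v$. Suppose that $\End(A)=\Z$ and that the reduction of $A$ at $v$ has positive $p$-rank. If $A(F)[p^\infty]$ were infinite, its Tate module would span a non-zero Galois-stable subspace of $V_pA$. This representation is irreducible by Faltings' Theorem \cite{Fa}. So all of $A[p^\infty]$ would be defined over $F$. Its reduction is infinite, which contradicts the finiteness of the residue field of $F$. Hence $A(F)[p^\infty]$ is finite. This property passes to products and to isogenous varieties.

\subsection{The exponent}
The exponent $-1$ of $\omega$ in Theorem \ref{ram} cannot be increased. Let $P_0$ satisfy hypothesis (i), and let $kP=P_0$ with $k$ prime to $p$. Division by $k$ is unramified above $v$, so $P$ satisfies the same hypothesis. Moreover $\hh(P)=k^{-2}\hh(P_0)$ and $\omega(P)\le k^2\omega(P_0)$.

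\subsection{What remains}
Proposition A holds for all points. The local condition enters only through Proposition B. That proposition gives nothing when the conjugates of $P$ have distinct reductions in large residue fields. For such points, on an abelian variety without a lift of Frobenius, our method does not reach Conjecture \ref{con}.

\end{document}
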